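\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}\newcommand{\Pp}{\mathbb P}
\newcommand{\D}{\mathbb D}\newcommand{\Q}{\mathbf Q}\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\langle #1\rangle}\newcommand{\smin}{s_{\min}}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cW}{\mathcal W}\newcommand{\Reg}{\mathrm{Reg}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Mobility edge of non-Hermitian heavy tailed matrices]
{Mobility edge of non-Hermitian\\ heavy tailed random matrices}
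\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be an $n\times n$ complex symmetric matrix whose entries on and above
the diagonal are i.i.d.\ isotropic $\alpha$-stable variables, or more general
heavy tailed Gaussian mixtures, divided by $n^{1/\alpha}$. We prove that for
every $0<\alpha<2$ this non-normal matrix undergoes an Anderson transition
across a single circle, whose radius is explicit. Inside the circle, all
eigenvectors are completely delocalized. Outside, all but a negligible fraction
of the eigenvectors are carried by a bounded number of coordinates, and the
eigenvalues converge locally to a planar Poisson process with explicit
intensity. Each phase contains a positive fraction of the spectrum. The proof
reduces the stability of the recursive equation for the bipartized resolvent to
a branching random walk, and carries the resulting criterion to the finite
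matrix at scales below the eigenvalue spacing.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

For an $n\times n$ complex matrix $M$, let $\mu_M$ and $\nu_M$ be the uniform
probability measures on its eigenvalues and on its singular values. If $M$ has
i.i.d.\ entries with finite variance, then $\mu_M$, once rescaled, converges to
the circular law \cite{TV}. Bordenave, Caputo and Chafa\"i \cite{BCC} treated
i.i.d.\ entries with tail index $0<\alpha<2$. They obtained an isotropic limit,
with a tail lighter than any power, from a recursive equation on the Poisson
weighted infinite tree. Campbell and O'Rourke \cite{CO} extended the convergence
to matrices whose mirrored entries are dependent.

These theorems say where the eigenvalues lie. The question which led Cizeau and
Bouchaud \cite{CB} to heavy tailed matrices is finer. They predicted a
\emph{mobility edge}: a sharp boundary in the spectrum, with delocalized
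eigenvectors on one side, and with localized eigenvectors and Poisson statistics
on the other. For real symmetric matrices, the prediction, as revised in
\cite{TBT}, is that such an edge exists if and only if $\alpha<1$. Partial
localization and delocalization were proved in \cite{BG1,BG2}. Complete
delocalization and GOE statistics were proved in \cite{ALY}, for $\alpha>1$ and
at small energies. Aggarwal, Bordenave and Lopatto \cite{ABL} established the
predicted criterion for the edge, and its uniqueness for $\alpha$ near $0$ or
$1$. There, localization and delocalization are measured by averages over
spectral windows which shrink after $n\to\infty$. Mobility edges for the Anderson
model on trees and regular graphs of large degree are obtained in \cite{AL,LL}.

Non-Hermitian Anderson transitions have been studied numerically, notably for
complex symmetric matrices \cite{HS,LOS}; see also \cite{Han} for Poisson and
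Ginibre statistics in block band matrices. We know of no non-Hermitian ensemble
for which a mobility edge has been proved to exist. The spectral theorem, which
underlies the Hermitian arguments, is not available.

\subsection{Main results}

We establish the transition for complex symmetric heavy tailed matrices, at the
level of individual eigenvectors and of local statistics. Fix $0<\alpha<2$ and
set $\beta=\alpha/2$. Let $(X_{jk})_{1\le j\le k}$ be i.i.d.\ copies of a variable
$X$, let $X_{kj}=X_{jk}$, and let
\[
H=n^{-1/\alpha}(X_{jk})_{1\le j,k\le n}.
\]
Thus $H^\top=H$, but $H$ is not normal. We assume throughout:
\begin{enumerate}
\item[(H)] $X=\sqrt A\,\xi$, where $\xi$ is a standard complex Gaussian variable
and $A>0$ is independent of $\xi$, with $\Pp(A>x)\sim x^{-\beta}/\Gamma(1+\beta)$
as $x\to\infty$.
\end{enumerate}
Then $\Pp(|X|>x)\sim x^{-\alpha}$. Up to scale, (H) covers the isotropic
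$\alpha$-stable law and the complex Student law.

Let $S$ be the isotropic $\beta$-stable complex variable such that
$\Pp(|S|>y)\sim y^{-\beta}$. Set
\[
F(y)=\Pp(|S|>y),\qquad \eta(y)=-\frac{yF'(y)}{F(y)},\qquad
\kappa_0=\left(\frac{\Gamma(\frac12-\frac\alpha4)\,\Gamma(1+\frac\alpha4)}
{\Gamma(\frac12+\frac\alpha4)\,\Gamma(1-\frac\alpha4)}\right)^2 .
\]
Lemma \ref{le:explicit} shows that $\kappa_0>1$ and that $\eta$ increases strictly
from $0$ to $\beta$. Hence the equations
\begin{equation}\label{eq:edge}
\eta(y_\alpha)=\beta\Big(1-\frac1{\kappa_0}\Big),\qquad
r_\alpha=y_\alpha F(y_\alpha)^{1/\alpha}
\end{equation}
define a unique radius $r_\alpha\in(0,\infty)$. The map $y\mapsto yF(y)^{1/\alpha}$
is an increasing bijection of $[0,\infty)$. Denote its inverse by $y(r)$, and put
\[
\rho(r)=\frac{F(y)}{2\pi r^2}\,\frac{\alpha\,\eta(y)}{\alpha-\eta(y)},
\qquad y=y(r).
\]
The first theorem shows that both sides of the circle $|z|=r_\alpha$ carry a
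positive fraction of the spectrum.

\begin{thm}[Limiting law]\label{th:law}
In probability, $\mu_H$ converges weakly to an isotropic law $\mu$ which depends
only on $\alpha$ and charges every disc centered at $0$. For $r\ge r_\alpha$ we
have $\mu(|z|>r)=F(y(r))$. In particular $\mu$ has density $\rho(|z|)$ on
$\{|z|>r_\alpha\}$, and $\mu(|z|>r)\sim r^{-\alpha}$ as $r\to\infty$.
\end{thm}

\begin{thm}[Delocalized phase]\label{th:deloc}
Let $r<r_\alpha$ and $\eps,p>0$. For $n\gg1$, with probability at least
$1-n^{-p}$, every unit eigenvector $u$ of $H$ whose eigenvalue has modulus at
most $r$ satisfies
\[
\|u\|_\infty\le n^{-1/2+\eps}.
\]
\end{thm}

Almost surely the eigenvalues $\lambda_1,\dots,\lambda_n$ of $H$ are simple. Let
$u_j$ be a unit eigenvector for $\lambda_j$. The condition number of $\lambda_j$
is $1/|u_j^\top u_j|$. We call $\lambda_j$ \emph{$(L,\eps)$-localized} if some $L$
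coordinates of $u_j$ carry at least $1-\eps$ of its squared norm and
$|u_j^\top u_j|\ge1/L$.

\begin{thm}[Localized phase]\label{th:loc}
Let $|z|>r_\alpha$, $r>r_\alpha$ and $\eps,B>0$.
\begin{enumerate}[(i)]
\item The point process $\sum_j\delta_{\sqrt n(\lambda_j-z)}$ converges in law to
the Poisson process on $\C$ with constant intensity $\rho(|z|)$.
\item $\displaystyle\lim_{L\to\infty}\liminf_{n\to\infty}
\Pp\big(\text{every $\lambda_j$ with $|\lambda_j-z|\le B/\sqrt n$ is
$(L,\eps)$-localized}\big)=1$.
\item $\displaystyle\lim_{L\to\infty}\limsup_{n\to\infty}\frac1n\,
\E\,\#\{j:|\lambda_j|>r,\ \lambda_j\text{ is not $(L,\eps)$-localized}\}=0$.
\end{enumerate}
\end{thm}

In contrast with the real symmetric case, a localized phase exists for all
$\alpha<2$. Roughly, a resonance of width $\eps$ has probability $\eps^2$ in the
plane, against $\eps$ on the line; this is why the integral \eqref{eq:c1} below
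converges on the whole range. Note also that $\mu$ is heavy tailed, unlike the
limit in \cite{BCC}. The eigenvalue theorem of \cite{CO} excludes the case
$X_{jk}=X_{kj}$, so it does not contain theorem \ref{th:law}.

Sections \ref{se:res} and \ref{se:rde} study the bipartized resolvent of
\cite{BCC} and its limiting equation. That the edge is given by the linear
stability of such an equation is an idea of \cite{AAT}, made rigorous in other
settings in \cite{AW,ABL}. Here, after a change of measure, the linearized
equation is exactly a smoothing transform in the sense of \cite{DL}. Uniqueness
of the edge comes from a log-concavity theorem of Simon \cite{Simon}.

Theorem \ref{th:deloc} is proved in section \ref{se:deloc}. We show that the
limiting equation holds approximately for regularizations down to $n^{-1+\eps}$,
by a moment argument in the spirit of \cite{Cha,HKR}. Section \ref{se:loc} proves
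theorem \ref{th:loc}(i)--(ii). Its core is a fractional moment bound, as in
\cite{AM}, weighted by a diagonal resolvent entry, as in \cite{ABL}. Our bound
holds for the finite matrix, has the sharp contraction constant, and is of order
$\theta>1$. This last feature yields both an analogue of Minami's estimate
\cite{Min} and the integrability needed in a Kac--Rice formula. Theorems
\ref{th:law} and \ref{th:loc}(iii) are proved in section \ref{se:law}.

We prove nothing on the critical circle itself, and we do not identify the local
statistics inside it. The Gaussian factor in (H) is used for small ball estimates
and for a local limit theorem; we have not tried to remove it.

\subsection{Notation}

The positive constants $c,C$ do not depend on $n$ and may change from line to
line. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails
with probability $O(n^{-p})$ for every $p$. We write $\D(z,r)$ for a disc, $\smin$
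for the smallest singular value, and $\av{c}=n^{-1}\sum_kc_k$. A prime denotes an
object built from the minor $H'$ obtained by deleting the first row and column;
averages keep the factor $1/n$. The conditional expectation given $H'$ is $\E_1$.
Finally,
\[
\Lambda(dx)=\frac\beta{2\pi}|x|^{-\beta-2}\,d^2x
\]
is the isotropic measure on $\C$ with $\Lambda(|x|>y)=y^{-\beta}$. If $(x_k)$ is a
Poisson process with intensity $\Lambda$, then $\sum x_k$ has the law of $S$, and
$S_+=\sum|x_k|$ is a positive $\beta$-stable variable.

\section{Bipartized resolvent matrix}\label{se:res}

\subsection{Removal of one index}

For $z\in\C$ and $t>0$, set $M=H-z$ and
\[
\Omega=t(t^2+MM^*)^{-1},\qquad K=M^*(t^2+MM^*)^{-1}.
\]
Since $M$ is symmetric, so is $K$, and the bipartized resolvent is
\[
R=\begin{pmatrix}-it&M\\M^*&-it\end{pmatrix}^{-1}
=\begin{pmatrix}i\Omega&\bar K\\K&i\bar\Omega\end{pmatrix}.
\]
Define
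\[
\omega_k=\Omega_{kk},\qquad g_k=K_{kk},\qquad
a_k=(\omega_k^2+|g_k|^2)^{1/2}\le1/t,\qquad\gamma_k=\omega_k/a_k\in(0,1].
\]
The $2\times2$ block $R_{kk}$ attached to the index $k$ is $a_k$ times a unitary
matrix. We have the Ward identity
\begin{equation}\label{eq:ward}
\Omega^2+K^*K=\Omega/t,\qquad\text{so that}\qquad
\sum_l\big(|\Omega_{kl}|^2+|K_{kl}|^2\big)=\omega_k/t .
\end{equation}
Let $h=(H_{k1})_{k\ge2}$, and put
\[
b=t+h^*\Omega'h,\qquad f=H_{11}-z-h^\top K'h .
\]
The Schur complement formula gives
\begin{equation}\label{eq:schur}
a_1=(b^2+|f|^2)^{-1/2},\qquad\omega_1=ba_1^2,\qquad g_1=\bar fa_1^2,\qquad
\gamma_1=ba_1,
\end{equation}
as well as $\Omega e_1=(\omega_1,-\omega_1\overline{K'h}-g_1\Omega'h)$. By
\eqref{eq:ward}, $1+\|K'h\|^2\le b/t$. Hence, for every $\eps>0$,
\begin{equation}\label{eq:omega2}
a_1^{\beta-1}(\Omega^2)_{11}\le(1+\eps)\,a_1^{1+\beta}\,h^*\Omega'^2h
+C_\eps\,a_1^\beta\gamma_1^3/t .
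\end{equation}
Moreover $R_{kk}-R'_{kk}=R_{k1}R_{11}^{-1}R_{1k}$, so that by \eqref{eq:ward}
\begin{equation}\label{eq:stab0}
\sum_{k\ge2}\|R_{kk}-R'_{kk}\|\le C\omega_1/(ta_1)\le C/t .
\end{equation}

If $u$ is a unit vector with $\|Mu\|\le t$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:evec}
|u(k)|^2\le(t^2+M^*M)^{-1}_{kk}\;u^*(t^2+M^*M)u\le2t\omega_k .
\end{equation}
Let $G=M^{-1}$. The singular value decomposition of the symmetric matrix $M$ has
the Takagi form $M=\sum s_jy_jy_j^\top$ with $(y_j)$ orthonormal. It shows that if
$\smin(M)\ge t$, then for all $x\in\C^n$ and all $k$,
\begin{equation}\label{eq:GK}
x^*\Omega x\le t\|Gx\|^2\le2\,x^*\Omega x,\qquad|G_{kk}-g_k|\le\omega_k .
\end{equation}

\subsection{Small ball estimates}

By (H) we may write $H_{11}=\sqrt{d_1}\,\xi_1$ and $h=D^{1/2}\xi$. Here
$D=\mathrm{diag}(d_k)_{k\ge2}$, the $d_k$ are i.i.d.\ copies of $n^{-1/\beta}A$, and
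$\xi=(\xi_k)_{k\ge2}$ is a standard complex Gaussian vector. Let $\E_\xi$ be the
expectation over $(\xi_1,\xi)$ only, and set
\[
\ell_k=d_ka'_k,\qquad\ell_*=\max_k\ell_k,\qquad\ell_+=\sum_k\ell_k,\qquad
\Theta^2=\sum_{k\ne l}d_kd_l\big(|\Omega'_{kl}|^2+|K'_{kl}|^2\big).
\]
Let $b^\circ,f^\circ,a^\circ$ be the values of $b,f,a_1$ when the off-diagonal entries
of $\Omega'$ and $K'$ are erased. Then
\begin{equation}\label{eq:off}
\E_\xi\big(|b-b^\circ|^2+|f-f^\circ|^2\big)\le C\Theta^2 .
\end{equation}

\begin{lem}[Small ball estimate]\label{le:crude}
Let $z$ range over a compact subset of $\C\setminus\{0\}$, and let $0<t\le1$,
$0\le\vartheta\le2$, $1<p<2$ and $L\ge1$. For every matrix $Q\ge0$ which does not
depend on $(\xi_1,\xi)$,
\[
\E_\xi\big[(\xi^*Q\xi)^\vartheta a_1^p\big]\le C\frac{(\tr Q)^\vartheta}{1+\ell_*},
\qquad
\E_\xi\big[(\xi^*Q\xi)^\vartheta a_1^p;\,a_1>L\big]\le
CL^{p-2}\frac{(\tr Q)^\vartheta}{1+\ell_*}.
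\]
The first bound holds for $p=2$ with an extra factor $\log(2/t)$. The same bounds
hold for $a^\circ$. In particular $\E_1a_1^p\le C$ for every $0<p<2$.
\end{lem}

\begin{proof}
Apply lemma \ref{le:gauss}(ii) with $N=D^{1/2}K'D^{1/2}$ and $P=D^{1/2}\Omega'D^{1/2}$,
or with their diagonal parts. Since $\|N\|+\|P\|\ge\ell_*$, we get
\[
\E_\xi[(\xi^*Q\xi)^\vartheta;\,a_1>y]\le
C(\tr Q)^\vartheta\min(y^{-1},y^{-2})/(1+\ell_*).
\]
Integrate over $0<y\le1/t$.
\end{proof}

\section{Limiting recursive equation}\label{se:rde}

For a finite measure $w$ on $[0,1]$, define
\[
m(w)=w([0,1]),\qquad q(w)=\int\gamma^\beta\,dw,\qquad
s(w)^\beta=\int(1-\gamma^2)^{\beta/2}\,dw .
\]
Let $z\in\C$ and $0\le t\le1$, with $|z|+t+m(w)>0$. Given a Poisson process
$(x_k,\gamma_k)$ with intensity $\Lambda\otimes w$, we set, in analogy with
\eqref{eq:schur},
\[
b=t+\sum_k|x_k|\gamma_k,\qquad f=z+\sum_kx_k\sqrt{1-\gamma_k^2},\qquad
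a=(b^2+|f|^2)^{-1/2}.
\]
Define the measure $T_{z,t}w$ on $[0,1]$ by $(T_{z,t}w)(\chi)=\E[a^\beta\chi(ba)]$. We
call $(z,t,w)$ a \emph{fixed point} if $T_{z,t}w=w$. It is \emph{trivial} if
$q(w)=0$.

In law, $b=t+q(w)^{1/\beta}S_+$ and $f=z+s(w)S$. The density of $S$ is at most
$C(1+|x|)^{-2}$, and $S_+$ has all negative moments. Since $q+s^\beta\ge m$, it
follows that
\begin{equation}\label{eq:apriori}
\E a^p\le C_p\big(|z|+t+m(w)^{1/\beta}\big)^{-p},\qquad0<p<2 .
\end{equation}
Therefore $T_{z,t}w$ is jointly continuous in $(z,t,w)$ for the weak topology.

Consider the fixed points with $|z|$ bounded. They satisfy $m=\E a^\beta$. By
\eqref{eq:apriori} we get $m\le C$. Hence $b$ and $f$ are tight, which gives $m\ge c$
and
\begin{equation}\label{eq:qt}
q(w)=\E[a^{2\beta}b^\beta]\ge c\,t^\beta .
\end{equation}
In particular these fixed points form a compact set.

\subsection{Explicit computations}

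The planar beta integral gives
\begin{equation}\label{eq:c1}
c_1:=\int\frac{|x|\,\Lambda(dx)}{|1+x|^{1+\beta}}
=\frac\beta{2\pi}\int\frac{d^2x}{|x|^{1+\beta}|1+x|^{1+\beta}}
=\frac{\Gamma(1+\beta)\,\Gamma(\frac{1-\beta}2)^2}
{2\,\Gamma(1-\beta)\,\Gamma(\frac{1+\beta}2)^2}.
\end{equation}

\begin{lem}[Identities for the stable law]\label{le:explicit}
For $y\ge0$,
\[
\E|y+S|^{-\beta}=F(y),\qquad
c_1\,\E|y+S|^{-\alpha}=\kappa_0F(y)\big(1-\eta(y)/\beta\big).
\]
Moreover $\kappa_0>1$, and $\eta$ increases strictly from $0$ to $\beta$.
\end{lem}

\begin{proof}
For $\zeta\ne0$, the average of $x/(\zeta+x)$ over the circle $|x|=r$ is
$\one_{r>|\zeta|}$. We use this twice, and the Mecke formula in between. For $y>0$,
\[
F(y)=\E\frac S{y+S}=\E\sum_k\frac{x_k}{y+S}
=\E\int\frac{x\,\Lambda(dx)}{y+S+x}=\E|y+S|^{-\beta}.
\]
The case $y=0$ follows by continuity.

The characteristic function of $S$ is $e^{-c_\beta|x|^\beta}$, with
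$c_\beta=2^{-\beta}\Gamma(1-\frac\beta2)/\Gamma(1+\frac\beta2)$. Thus, for $0<p<2$, with
$J_0$ the Bessel function,
\[
\E|y+sS|^{-p}=C_p\int_0^\infty x^{p-1}J_0(xy)\,e^{-c_\beta s^\beta x^\beta}\,dx .
\]
For $p=\beta$ the left side equals $s^{-\beta}F(y/s)$. Differentiating with respect
to $s^\beta$ at $s=1$ shows that $\E|y+S|^{-\alpha}$ is proportional to
$F(y)(1-\eta(y)/\beta)$. The constant is $\E|S|^{-\alpha}$, since $\eta(0)=0$.

Now $S=\sqrt W\xi$ in law, where $\xi$ is a standard complex Gaussian and $W$ is an
independent positive variable with $\E e^{-xW}=\exp(-c_\beta(4x)^{\beta/2})$. Hence
\[
\E|S|^{-\alpha}=\Gamma(1-\beta)\,\E W^{-\beta}
=\frac{2\,\Gamma(1-\beta)\,\Gamma(1+\frac\beta2)^2}
{\Gamma(1+\beta)\,\Gamma(1-\frac\beta2)^2}=\frac{\kappa_0}{c_1}.
\]
With $\psi=\Gamma'/\Gamma$, which is increasing,
$\log\kappa_0=2\int_{-\beta/2}^{\beta/2}(\psi(1+x)-\psi(\frac12+x))\,dx>0$.

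By \cite{Simon}, the logarithm of a positive stable variable of index at most
$1/2$ has a log-concave density. This applies to $W$, whose index is $\beta/2$.
The density of $\log|\xi|^2$ is log-concave too, and hence so is that of $\log|S|$.
Its hazard rate at $\log y$ is $\eta(y)$, which is therefore nondecreasing. The
second identity and the bound $\E|y+S|^{-\alpha}\le Cy^{-\alpha}$ give
$\eta(\infty)=\beta$. Finally $F(y)=\E e^{-y^2/W}$ is analytic on $(0,\infty)$, so
$\eta$ is strictly increasing.
\end{proof}

By \eqref{eq:qt}, a trivial fixed point has $t=0$ and $w=s^\beta\delta_0$. The
equation then reads $s^\beta=\E|z+sS|^{-\beta}$, that is, $s^\alpha=F(|z|/s)$. Its
unique solution is
\[
s=\sigma(|z|),\qquad\text{where}\quad\sigma(r)=F(y(r))^{1/\alpha}.
\]
Set $\kappa(z,s)=c_1\E|z+sS|^{-\alpha}$ and $\kappa(r)=\kappa(r,\sigma(r))$. By lemma
\ref{le:explicit},
\[
\kappa(r)=\kappa_0\big(1-\eta(y(r))/\beta\big).
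\]
Thus $\kappa$ is strictly decreasing, and $\kappa(r_\alpha)=1$ by \eqref{eq:edge}.

\subsection{Stability of the trivial fixed point}

For $b_0\ge0$, $f_0\ne0$ and $\gamma\in[0,1]$, we claim that
\begin{equation}\label{eq:key}
\int|x|\Big((b_0+\gamma|x|)^2+\big|f_0+x\sqrt{1-\gamma^2}\big|^2\Big)^{-(1+\beta)/2}
\Lambda(dx)\le c_1|f_0|^{-\alpha}.
\end{equation}
Indeed, the expression in parentheses is at least
$|x|^2+|f_0|^2+2\sqrt{1-\gamma^2}\,\Re(\bar f_0x)$. By convexity, the circular average
of a negative power of the latter is largest for $\gamma=0$. In that case we use
scaling and \eqref{eq:c1}.

\begin{prop}[Stability outside]\label{pr:out}
Let $r_\alpha<r_1<r_2$. There is $q_0>0$ such that every fixed point with $t=0$,
$r_1\le|z|\le r_2$ and $q(w)\le q_0$ is trivial. If $r_2$ is large enough, every
fixed point with $t=0$ and $|z|=r_2$ is trivial.
\end{prop}

\begin{proof}
At a fixed point with $t=0$, the Mecke formula and \eqref{eq:key} give
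\[
\int\gamma\,dw=\E\Big[a^{1+\beta}\sum_k|x_k|\gamma_k\Big]\le
\kappa(z,s(w))\int\gamma\,dw .
\]
So the fixed point is trivial as soon as $\kappa(z,s(w))<1$. For small $q_0$ this
holds because, by compactness, $s(w)$ is close to $\sigma(|z|)$. For large $|z|$ it
holds because $\kappa(z,s)\le C|z|^{-\alpha}$.
\end{proof}

\begin{prop}[Instability inside]\label{pr:in}
Let $r<r_\alpha$. There is $q_0>0$ such that no fixed point with $|z|\le r$ and
$0\le t\le1$ satisfies $0<q(w)\le q_0$.
\end{prop}

\begin{proof}
Otherwise there are fixed points $(z_j,t_j,w_j)$ with $0<q_j=q(w_j)\to0$. We may
assume that they converge to $(z,0,\sigma^\beta\delta_0)$, where $\sigma=\sigma(|z|)$.

Let $\pi_j$ be the law of $\gamma/q_j^{1/\beta}$ under $w_j/m(w_j)$. By the fixed point
equation, $\pi_j$ is the law of $ab/q_j^{1/\beta}$ under the measure
$a^\beta\Pp/m(w_j)$. In law, $b/q_j^{1/\beta}=t_j/q_j^{1/\beta}+S_+$, which is tight in
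$(0,\infty)$ by \eqref{eq:qt}. Also $a$ converges in law to $|z+\sigma S|^{-1}$, and
$a^\beta$ is uniformly integrable. Hence, along a subsequence, $\pi_j$ converges to a
probability measure $\pi$ on $(0,\infty)$.

Let $(x_k)$ be a Poisson process with intensity $\sigma^\beta\Lambda$. Set
$T_k=|x_k|/|z+\sum_lx_l|$, and let $\hat\Pp$ be the probability measure with density
$\sigma^{-\beta}|z+\sum_lx_l|^{-\beta}$. We pass to the limit in the inequality
$ab\ge a\sup_k|x_k|\gamma_k$. This shows that $\pi$ stochastically dominates
$\sup_kT_k\varrho_k$, where $(T_k)$ is drawn under $\hat\Pp$ and the $\varrho_k$ are
independent of it and i.i.d.\ with law $\pi$.

Now iterate. Attach independent copies of $(T_k)$ to the vertices of a tree, and
let $T_v$ be the product of the weights from the root to $v$. For every $L$,
\begin{equation}\label{eq:dom}
\pi\ \text{ stochastically dominates }\ \sup_{|v|=L}T_v\varrho_v .
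\end{equation}

For a test function $\chi\ge0$, the Mecke formula and scaling give
\[
\hat\E\sum_kT_k\,\chi(\log T_k)=\E|z+\sigma S|^{-\alpha}\;\frac\beta{2\pi}
\int\chi\Big(\log\frac{|x|}{|1+x|}\Big)\frac{d^2x}{|x|^{1+\beta}|1+x|^{1+\beta}} .
\]
The right side is $\kappa(|z|)\,\E\chi(\mathcal Y_1)$ for a variable $\mathcal Y_1$ with
finite positive variance. The change of variable $x\mapsto-1-x$ shows that
$\mathcal Y_1$ is symmetric. Let $(\mathcal Y_L)$ be the associated random walk. Since
$\kappa(|z|)>1$, the central limit theorem gives, for large $L$,
\[
\hat\E\,\#\{|v|=L:T_v\ge2\}=\kappa(|z|)^L\,\E[e^{-\mathcal Y_L};\,\mathcal Y_L\ge\log2]
\ge c\,\kappa(|z|)^Le^{-\sqrt L}>1 .
\]
As in \cite{Big}, these vertices generate a supercritical Galton--Watson process.
With probability $p_0>0$ it survives, and then for each $j$ some vertex of depth
$jL$ has $T_v\ge2^j$. By \eqref{eq:dom}, $\pi([2^jy,\infty))\ge p_0\,\pi([y,\infty))$ for
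all $j$ and all $y>0$. Letting $j\to\infty$ gives a contradiction.
\end{proof}

\section{Delocalized phase}\label{se:deloc}

\subsection{Approximate fixed points}

The finite counterpart of $w$ is the random measure
\[
w_{z,t}=\frac1n\sum_ka_k^\beta\,\delta_{\gamma_k},\qquad\text{for which}\quad
m(w_{z,t})=\av{a^\beta},\quad q(w_{z,t})=\av{\omega^\beta}.
\]
If $\chi$ is Lipschitz, then $a_k^\beta\chi(\gamma_k)$ is a $\beta$-H\"older function of
$R_{kk}$. So \eqref{eq:stab0} and Jensen's inequality give
\begin{equation}\label{eq:stab}
|w_{z,t}(\chi)-w'_{z,t}(\chi)|\le C_\chi(nt)^{-\beta}.
\end{equation}

\begin{lem}[One step]\label{le:step}
Fix $\eps,c>0$, and consider deterministic minors $H'$ and parameters
$t\in[n^{-1+\eps},1]$.
\begin{enumerate}[(i)]
\item There is $C_0$ such that, for $n\gg1$, we have $\E_1a_1^\beta\le C_0$ whenever
$|z|+t+m(w'_{z,t})\ge c$.
\item If $(z_n,t_n,w'_{z_n,t_n})\to(z,t,w)$ with $|z|+t+m(w)>0$, then
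$\E_1[a_1^\beta\chi(\gamma_1)]\to(T_{z,t}w)(\chi)$ for every continuous $\chi$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\beta<p<1$. We have $a_1\le1/t\le n$, and lemma \ref{le:gauss}(ii) gives
$\E_\xi a_1^p\le C(|z|+\ell_*)^{-p}$. By \eqref{eq:tails},
\[
\Pp(\ell_*\le y\mid H')\le\exp\big(-c'\,m(w'_{z,t})\,y^{-\beta}\big)\qquad
\text{for }y\ge n^{-\eps}.
\]
Thus $\E_1a_1^p\le C$. This proves (i), and the uniform integrability needed in
(ii). Next, \eqref{eq:ward} and lemma \ref{le:heavy}(ii) show that $\Theta\to0$ in
probability. By \eqref{eq:off} we may replace $(b,f)$ by $(b^\circ,f^\circ)$, and lemma
\ref{le:heavy}(iii) concludes.
\end{proof}

\begin{prop}[Approximate fixed points]\label{pr:approx}
Let $\cC$ be a closed set of triples $(z,t,w)$ with $0\le t\le1$, on which $|z|$ is
bounded and $|z|+t+m(w)\ge2c>0$. Assume that $\cC$ contains no fixed point, and let
$\eps>0$. Then w.o.p.\ we have $(z,t,w_{z,t})\notin\cC$ for all $z$ and all
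$t\in[n^{-1+\eps},1]$.
\end{prop}

\begin{proof}
Call an open set $\mathcal V\subset\{|z|+t+m>c\}$ \emph{separated} if there are a
Lipschitz function $\chi$, a real $x$ and $\eps'>0$ with the two following
properties. First, $w(\chi)\ge x+\eps'$ on $\mathcal V$. Second, for $n\gg1$, we have
$\E_1[a_1^\beta\chi(\gamma_1)]\le x$ whenever $(z,t,w'_{z,t})\in\mathcal V$ and
$t\ge n^{-1+\eps}$.

By lemma \ref{le:step}(ii), every point of $\cC$ has a separated neighborhood. By
lemma \ref{le:step}(i), the set $\{m>C_0+c+1\}$ is separated, with $\chi=1$. Each set
$\cC\cap\{m\le C\}$ is compact. So $\cC$ is covered by finitely many sets $\{Z=1\}$,
where $Z\in[0,1]$ vanishes outside a separated set and is a Lipschitz function of
$z$, $t$ and finitely many integrals of Lipschitz functions against $w$.

Fix $(z,t)$, and let $Z,Z'$ be the values of such a function at $w_{z,t}$ and
$w'_{z,t}$. By \eqref{eq:stab}, $|Z-Z'|\le\eps_n:=Cn^{-\eps\beta}$. For an integer
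$k\ge2$, exchangeability gives
\begin{align*}
(x+\eps')\,\E Z^k&\le\E[w_{z,t}(\chi)Z^k]=\E[a_1^\beta\chi(\gamma_1)Z^k]\\
&\le x\,\E Z'^k+C_k\eps_n\,\E\big[a_1^\beta(Z'^{k-1}+\eps_n^{k-1})\big].
\end{align*}
We have $a_1^\beta\le n$, and $\E_1a_1^\beta\le C_0$ on $\{Z'>0\}$. Therefore
$\eps'\E Z^k\le C_k(\eps_n\E Z^{k-1}+n\eps_n^k)$, and Young's inequality yields
$\E Z^k\le C_kn\eps_n^k$. Since $k$ is arbitrary, $Z<1/2$ w.o.p. Finally $R$ is
$Cn^2$-Lipschitz in $(z,t)$, so a union bound over a net of polynomial size
concludes.
\end{proof}

\subsection{Proof of theorem \ref{th:deloc}}

Let $q_0$ be given by proposition \ref{pr:in}. By \eqref{eq:qt}, the set
\[
\cC=\{|z|\le r,\ q(w)=q_0\}\cup\{|z|\le r,\ t=1,\ q(w)\le q_0\}
\]
contains no fixed point. We apply proposition \ref{pr:approx} and use continuity
in $t$. W.o.p., $\av{\omega^\beta}>q_0$ for all $|z|\le r$ and all $t\in[n^{-1+\eps},1]$.

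Fix $|z|\le r$, $t=n^{-1+\eps}$ and an integer $L$. By \eqref{eq:stab}, w.o.p.\ the
minor satisfies $\av{\omega'^\beta}\ge q_0/2$. We condition on such a minor. Each index
contributes $o(1)$ to this average, so we can split the indices into $L$ groups,
each contributing at least $q_0/(4L)$.

Say that $l$ is \emph{tied} to $k$ if $|\Omega'_{kl}|^2>\omega'_k\omega'_l/(4L^2)$. By
\eqref{eq:ward}, the sum of $\omega'_l$ over the indices tied to $k$ is at most
$4L^2/t$. By Jensen's inequality, they contribute at most $(4L^2/nt)^\beta=o(1)$ to
$\av{\omega'^\beta}$.

Choose successively an index $k_j$ in the $j$-th group, not tied to
$k_1,\dots,k_{j-1}$, such that $d_{k_j}\omega'_{k_j}\ge n^{-\eps}$. By \eqref{eq:tails},
each step fails with probability at most $\exp(-cn^{\eps\beta})$. If all steps
succeed, the corresponding $L\times L$ principal submatrix of
$P=D^{1/2}\Omega'D^{1/2}$ is at least $n^{-\eps}/2$ times the identity. Then
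\[
\Pp_\xi(b\le n^{-2\eps})\le e\,\E_\xi e^{-n^{2\eps}\xi^*P\xi}
=e\det(1+n^{2\eps}P)^{-1}\le e\,(n^\eps/2)^{-L}.
\]
Since $L$ is arbitrary, $\omega_1\le1/b\le n^{2\eps}$ w.o.p. The same bound then holds
w.o.p.\ for all indices and all $z$ in a $t$-net of $\{|z|\le r\}$. By
\eqref{eq:evec}, every unit eigenvector with eigenvalue in this disc satisfies
$\|u\|_\infty^2\le2n^{-1+3\eps}$. As $\eps$ is arbitrary, the theorem follows. \qed

\section{Localized phase}\label{se:loc}

Fix an annulus $\cA=\{r_1\le|z|\le r_2\}$ with $r_1>r_\alpha$ and $r_2$ large. All
estimates below are uniform over $\cA$.

\subsection{Fractional moments}

Call a minor \emph{$\eps$-good} at $(z,t)$ if its measure $w_{z,t}$ is within $\eps$
of $\sigma(|z|)^\beta\delta_0$ in the bounded Lipschitz distance.

\begin{lem}[Good minors]\label{le:good}
For every $\eps>0$, w.o.p., $H$ and the minors obtained by deleting its first
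$j\le2\log^2n$ rows and columns are $\eps$-good for all $z\in\cA$ and all
$t\in[n^{-3/4},n^{-1/4}]$.
\end{lem}

\begin{proof}
Take $q_0$ from proposition \ref{pr:out}. Consider the triples with $z\in\cA$ which
satisfy one of three conditions: $q(w)=q_0$; or $|z|=r_2$ and $q(w)\ge q_0$; or
$q(w)\le q_0$ and $w$ is at distance at least $\eps/2$ from $\sigma(|z|)^\beta\delta_0$.
This closed set contains no fixed point with $t=0$. By compactness, it contains
none with $t\le t_*$, for some $t_*>0$. Apply proposition \ref{pr:approx}, and move
$z$ continuously inward from the circle $|z|=r_2$. This proves the claim for $H$.
For the minors, iterate \eqref{eq:stab}.
\end{proof}

\begin{prop}[Contraction]\label{pr:contr}
There are $\eps>0$, $\bar\kappa<1$ and $1<\theta<\min(1+\beta,2-\beta)$ such that the
following holds for $n\gg1$. For $z\in\cA$, $t\in[n^{-3/4},1]$, every $\eps$-good
minor $H'$, every deterministic $Q\ge0$ and $\vartheta\in\{1,\theta\}$,
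\[
\E_1\big[a_1^{\beta+\vartheta}(h^*Qh)^\vartheta\big]\le
\frac{\bar\kappa}n\sum_k(a'_k)^{\beta-\vartheta}Q_{kk}^\vartheta .
\]
\end{prop}

\begin{proof}
Fix $1<\theta_0<\min(1+\beta,2-\beta)$. Let $\vartheta\in[1,\theta_0]$, $p=\beta+\vartheta$,
$L\ge1$ and $\hat a=\min(a^\circ,L)$.

\emph{Step 1: reduction to one index.} The quantity $\min(a_1,L)^p$ is a
$CL^{p+1}$-Lipschitz function of $(b,f)$. By lemma \ref{le:crude}, \eqref{eq:off} and
the Cauchy--Schwarz inequality,
\[
\E_\xi[a_1^p(h^*Qh)^\vartheta]\le\E_\xi[\hat a^p(h^*Qh)^\vartheta]
+C(\tr DQ)^\vartheta\mathcal R,
\]
where
\[
\mathcal R=\frac{L^{p-2}}{1+\ell_*}+\min\Big(\frac1{1+\ell_*},\,L^{p+1}\Theta\Big).
\]
The variable $\hat a$ is unchanged by the sign flips $\xi_k\mapsto-\xi_k$. Under
independent uniform flips, $h^*Qh$ has mean $U=\sum_k|h_k|^2Q_{kk}$ and second moment
at most $3U^2$. Its moment of order $\vartheta$ is thus at most
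$3^{\vartheta-1}U^\vartheta$.

Let $V_k=\ell_k|\xi_k|^2$, $V_+=\sum_kV_k$ and $y_k=(Q_{kk}/a'_k)^\vartheta$. By Jensen's
inequality,
\[
U^\vartheta\le V_+^{\vartheta-1}\sum_kV_ky_k,\qquad
(\tr DQ)^\vartheta\le\ell_+^{\vartheta-1}\sum_k\ell_ky_k .
\]
Write $\mathbf E_k=n(a'_k)^{-\beta}\E_1$. It now suffices to prove that, for all $k$,
\begin{equation}\label{eq:goal}
3^{\vartheta-1}\mathbf E_k[V_kV_+^{\vartheta-1}\hat a^p]
+C\,\mathbf E_k[\ell_k\ell_+^{\vartheta-1}\mathcal R]\le\bar\kappa .
\end{equation}

\emph{Step 2: the error term.} By \eqref{eq:tails},
$\mathbf E_k\one_{\ell_k>y}\le Cy^{-\beta}$. The sum $\ell_+-\ell_k$ is independent of
$\ell_k$. By lemma \ref{le:heavy}(i), its moment of order $\vartheta-1<\beta$ is at most
$C(1+m(w'_{z,t}))$. Hence, for any minor,
\begin{equation}\label{eq:bias}
\mathbf E_k\Big[\frac{\ell_k\ell_+^{\vartheta-1}}{1+\ell_*}\Big]\le C\big(1+m(w'_{z,t})\big),
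\end{equation}
and the region $\ell_k\notin[1/J,J]$ contributes at most $J^{-c}$ times the right
side, for $J\ge1$.

Suppose now that $\ell_k\in[1/J,J]$. The terms of $\Theta^2$ which do not involve $k$
tend to $0$ in probability, by \eqref{eq:ward} and lemma \ref{le:heavy}(ii). The other
terms add up to $2\ell_k\sum_{l\ne k}d_lc_l$, where the $c_l\ge0$ satisfy
$\av{c}\le1/(nt)$ by \eqref{eq:ward}. They tend to $0$ by lemma \ref{le:heavy}(i).
Consequently
\[
\mathbf E_k[\ell_k\ell_+^{\vartheta-1}\mathcal R]\le CL^{p-2}+o(1),
\]
uniformly over $k$ and over good minors.

\emph{Step 3: the main term for $\vartheta=1$.} Consider a sequence of good minors and
indices along which $z$, $t$, $\gamma'_k$ and $w'_{z,t}$ converge, the last one to $w$.
By lemma \ref{le:crude} and step 2, the region $\ell_k\notin[1/J,J]$ contributes
$O(J^{-c})$ to $\mathbf E_k[V_k\hat a^{1+\beta}]$. Under $\mathbf E_k$, the distribution of
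$h_k^2a'_k$ converges vaguely to $\Lambda$. The contribution of the other indices to
$(b^\circ,f^\circ)$ is independent of $h_k$, and converges by lemma \ref{le:heavy}(iii).
As $\hat a$ is bounded and continuous, \eqref{eq:key} gives
\[
\limsup_{n\to\infty}\mathbf E_k[V_k\hat a^{1+\beta}]\le\kappa(z,s(w)).
\]
We have $\kappa(|z|)\le\kappa(r_1)<1$. So if $\eps$ is small, the right side is at most
some $\kappa_1<1$, which does not depend on $L$.

\emph{Step 4: the main term for $\vartheta>1$.} We have
\[
V_kV_+^{\theta_0-1}\le\ell_k\ell_+^{\theta_0-1}\big(|\xi_k|^2+V_+/\ell_+\big)^{\theta_0},
\]
and the last parenthesis is a Hermitian form in $\xi$ of trace $2$. By lemma
\ref{le:crude} and \eqref{eq:bias},
$\mathbf E_k[V_kV_+^{\theta_0-1}\hat a^{\beta+\theta_0}]\le C$, uniformly in $L$. With
$\tau=(\vartheta-1)/(\theta_0-1)$, H\"older's inequality gives
\[
\mathbf E_k[V_kV_+^{\vartheta-1}\hat a^p]\le(\kappa_1+o(1))^{1-\tau}C^\tau .
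\]
We obtain \eqref{eq:goal} by choosing first $\theta$ close to $1$, and then $L$ large.
\end{proof}

\begin{cor}[Moment bounds]\label{co:mom}
Let $z\in\cA$ and $t\in[n^{-3/4},n^{-1/4}]$, and let $\cG$ be an event which depends
only on $H'$. Then
\begin{gather}
\E\av{a^\beta\gamma^\theta}\le Ct^\theta,\qquad\E\av{(\omega/t)^\beta}\le C,\qquad
\E\av{(\Omega^2)_{kk}^\beta}\le Ct^{\beta(\theta-1)},\label{eq:mom}\\
\E[\omega_1;\cG]\le Ct\log n\;\Pp(\cG)^{1-1/\theta}+n^{-10},\qquad
\Pp(\smin(H-z)\le2t)\le Cnt^2\log n .\label{eq:weg}
\end{gather}
The same bounds hold when $H$ is replaced by a minor of bounded codimension.
\end{cor}

\begin{proof}
Let $\Psi_j$ be the value of $\E\av{a^\beta\gamma^\theta}$ for the $j$-th minor of lemma
\ref{le:good}. By \eqref{eq:schur}, for any $\eps'>0$,
\[
a_1^\beta\gamma_1^\theta=a_1^{\beta+\theta}b^\theta\le
a_1^{\beta+\theta}\big((1+\eps')(h^*\Omega'h)^\theta+C_{\eps'}t^\theta\big).
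\]
We use proposition \ref{pr:contr} with $Q=\Omega'$, and lemma \ref{le:crude}. Their
proofs apply equally to the successive minors, so
\[
\Psi_j\le(1+\eps')\bar\kappa\,\Psi_{j+1}+Ct^\theta+n^{-10}.
\]
Choose $\eps'$ with $(1+\eps')\bar\kappa<1$. Since $\Psi_j\le n$, iterating $\log^2n$ times
gives the first bound.

The same iteration, started from \eqref{eq:omega2} with $Q=\Omega'^2$ and $\vartheta=1$,
gives $\E\av{a^{\beta-1}(\Omega^2)_{kk}}\le Ct^{\theta-1}$. For $x\ge0$, H\"older's
inequality gives $\E x^\beta\le(\E a_1^{\beta-1}x)^\beta(\E a_1^\beta)^{1-\beta}$. Taking
$x=\omega_1/t$ and $x=(\Omega^2)_{11}$ completes the proof of \eqref{eq:mom}.

Next, $\omega_1=a_1^2(t+h^*\Omega'h)$. Lemma \ref{le:crude} with $p=2$ and
$\E_1[\ell_k/(1+\ell_k)]\le C(a'_k)^\beta/n$ yield
\[
\E_1\omega_1\le C\log n\,\big(t+\av{a'^\beta\gamma'}\big).
\]
W.o.p.\ $\av{a'^\beta}\le C$, and then
$\av{a'^\beta\gamma'}\le C\av{a'^\beta\gamma'^\theta}^{1/\theta}$. H\"older's inequality gives
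the first bound in \eqref{eq:weg}. The second follows, because at most
$5t\tr\Omega$ singular values lie in $[0,2t]$.
\end{proof}

\subsection{Localization of the eigenvectors}

From now on $t=n^{-3/4}$, the point $z$ lies in the interior of $\cA$, and
$\cW=\D(z,B/\sqrt n)$ with $B$ fixed. The entries of $H$ have a joint density, so
a.s.\ $H$ and $H'$ have simple and disjoint spectra. For $\lambda\in\C$, set
\[
G'=(H'-\lambda)^{-1},\qquad v=G'h,\qquad\Sigma=h^\top G'h,\qquad
Z=v^\top v=h^\top G'^2h .
\]
Then $\partial_\lambda\Sigma=Z$, and
\[
f(\lambda):=H_{11}-\lambda-\Sigma=\frac{\det(H-\lambda)}{\det(H'-\lambda)} .
\]
If $\lambda$ is an eigenvalue of $H$, its unit eigenvector $u$ is proportional to
$(1,-v)$. Thus
\begin{equation}\label{eq:uv}
|u(1)|^{-2}=1+\|v\|^2,\qquad u^\top u/u(1)^2=1+Z .
\end{equation}

We say that an index $i$ is \emph{regular} for $\lambda_j$ if $|u_j(i)|^2\ge t$ and if
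the matrix $H-\lambda_j$, with its $i$-th row and column deleted, has $\smin\ge t$. For
$i=1$ and $\lambda=\lambda_j$, this is the event
\[
\Reg=\{\smin(H'-\lambda)\ge t,\ 1+\|v\|^2\le1/t\}.
\]

\begin{lem}[Regular indices]\label{le:reg}
There is $c>0$ such that, with probability tending to $1$, every $\lambda_j\in\cW$
satisfies $\sum_{i\text{ not regular}}|u_j(i)|^2\le n^{-c}$.
\end{lem}

\begin{proof}
Cover $\cW$ by $O(1/nt^2)$ discs of radius $t/2$. Let $z'$ be one of the centers, and
compute $b$ and $\omega_i$ at $(z',t)$. Suppose that the index $1$ is not regular for
an eigenvalue $\lambda$ in this disc, and that $\smin(H'-z')\ge2t$. Then
$\smin(H'-\lambda)\ge t$, so $1+\|v\|^2>1/t$. The resolvent identity gives
$\|v\|\le2\|(H'-z')^{-1}h\|$, and hence $b\ge1/10$ by \eqref{eq:GK}.

So if $1$ is not regular, the event
\[
E_1=\{\smin(H'-z')<2t\}\cup\{b\ge1/10\}
\]
occurs. Define $E_i$ in the same way for the other indices. By \eqref{eq:evec}, the
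sum in the statement is at most $2t\sum_i\omega_i\one_{E_i}$, for every eigenvalue in
the disc.

On $\{b\ge1/10\}$ we have $a_1\le10$, and so
$\omega_1\le Ca_1^{\beta+\theta}b^\theta=Ca_1^\beta\gamma_1^\theta$. By corollary \ref{co:mom},
\[
\E\Big[2t\sum_i\omega_i\one_{E_i}\Big]\le
Cnt^2\Big(\log n\,(nt^2\log n)^{1-1/\theta}+t^{\theta-1}\Big)\le nt^2\,n^{-2c}.
\]
Markov's inequality and a union bound over the discs conclude.
\end{proof}

Let $p$ be the density of $H_{11}$. Let $\Q_\lambda$ be the law of $(H',D,\xi)$
multiplied by $p(\lambda+\Sigma)\one_\Reg$. Under $\Q_\lambda$ we set
$H_{11}=\lambda+\Sigma$, so that $\lambda$ is an eigenvalue of $H$. We apply the area
formula to the meromorphic map $\lambda\mapsto\lambda+\Sigma$, whose Jacobian is
$|1+Z|^2$. This gives the Kac--Rice formula
\begin{equation}\label{eq:KR}
\E\sum_j\Phi(\lambda_j,H)\,\one_{\{1\text{ regular for }\lambda_j\}}
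=\int\Q_\lambda\big[|1+Z|^2\,\Phi(\lambda,H)\big]\,d^2\lambda .
\end{equation}

\begin{lem}[Kac--Rice bounds]\label{le:Q}
Uniformly in $\lambda\in\cA$, the following holds.
\begin{enumerate}[(i)]
\item $\Q_\lambda[(1+\|v\|^2)^\theta]\le C$.
\item $\Q_\lambda(\cG)\le C\,\Pp(\cG)$ if $\cG$ depends only on $(H',D)$.
\item $\Q_\lambda(h^*Qh>1)\le C\,\E\min(1,\tr DQ)$ if $Q\ge0$ depends only on $H'$.
\end{enumerate}
The same holds, uniformly in $\eps>0$, if $p$ is replaced by the density $p_\eps$ of
$\sqrt\eps\,\xi_1$.
\end{lem}

\begin{proof}
Integrating against $p(\lambda+\Sigma)$ evaluates the density of $H_{11}-\Sigma$ at
$\lambda$. So (ii) and (iii) follow from lemma \ref{le:gauss}(i) with $P=0$ and
$N=D^{1/2}G'D^{1/2}$.

For (i), take $P=D^{1/2}\Omega'D^{1/2}$, with $\Omega'$ computed at $(\lambda,t)$. On $\Reg$,
\eqref{eq:GK} gives $\xi^*P\xi\le1$, $\|v\|^2\le2\xi^*P\xi/t$ and
$\|N\|+\|P\|\ge\ell_*/2$. By lemma \ref{le:gauss}(i), Jensen's inequality and
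\eqref{eq:bias},
\[
\Q_\lambda[\|v\|^{2\theta}]\le\frac C{t^\theta}\,
\E\frac{(\sum_k\ell_k\gamma'_k)^\theta}{1+\ell_*}
\le\frac C{t^\theta}\,\E\big[(1+\av{a'^\beta})\av{a'^\beta\gamma'^\theta}\big].
\]
This is bounded, by \eqref{eq:mom} and lemma \ref{le:good}.
\end{proof}

\begin{proof}[Proof of theorem \ref{th:loc}(ii)]
By exchangeability, \eqref{eq:uv}, \eqref{eq:KR} and the bound $|1+Z|\le1+\|v\|^2$,
\begin{equation}\label{eq:lp}
\E\sum_{\lambda_j\in\cW}\ \sum_{i\text{ regular}}\frac{|u_j(i)|^{4-2\theta}}{|u_j^\top u_j|}
=n\int_\cW\Q_\lambda\big[|1+Z|(1+\|v\|^2)^{\theta-1}\big]\,d^2\lambda\le CB^2 .
\end{equation}
So the double sum is at most $J$ with probability at least $1-CB^2/J$. Suppose that
this happens, together with the event of lemma \ref{le:reg}. Since $4-2\theta<2$, each
$\lambda_j\in\cW$ contributes at least $1/(2|u_j^\top u_j|)\ge1/2$. Hence $\cW$ contains at
most $2J$ eigenvalues, and each of them has $|u_j^\top u_j|\ge1/(2J)$. Moreover, the
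coordinates with $|u_j(i)|^2<\delta$ have total mass at most $J\delta^{\theta-1}+n^{-c}$,
and there are at most $1/\delta$ other coordinates. Take $\delta$ small.
\end{proof}

\subsection{Decoupling}

Let $\Pi=\sum_j\delta_{\zeta_j}$, where $\zeta_j=\sqrt n(\lambda_j-z)$, and define $\Pi'$
from $H'$ in the same way. The proof above shows that $\Pi$ is tight, and it applies
to $\Pi'$ as well. In the rest of the section, $G=(H-\lambda)^{-1}$ and
$\cE=\{\smin(H-\lambda)\ge t\}$. By \eqref{eq:weg}, $\Pp(\cE)\to1$. By \eqref{eq:GK} and
\eqref{eq:mom}, $\av{\|Ge_k\|^{2\beta}}$ is tight.

\begin{lem}[Square of the resolvent]\label{le:G2}
Let $c_2=(\theta-1)/8$. Uniformly in $\lambda\in\cA$, we have
$\av{(n^{c_2-1}\|G^2e_k\|^2)^\beta}\to0$ in probability. The same holds for $G'$.
\end{lem}

\begin{proof}
Let $K_0$ be the matrix $K$ at $(\lambda,t_0)$, with $t_0=n^{-1/4}$. On $\cE$, the singular
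value decomposition gives
\[
\|(G-K_0)e_k\|^2\le C\sum_{t'}(\Omega(\lambda,t')^2)_{kk},
\]
where $t'$ runs over the numbers $2^{-j}t_0\ge t$ with $j\ge0$. So by \eqref{eq:mom},
\[
\E\big[\av{\|(G-K_0)e_k\|^{2\beta}};\cE\big]\le Ct_0^{\beta(\theta-1)}=Cn^{-2c_2\beta}.
\]
By \eqref{eq:GK} and \eqref{eq:weg}, $\|G\|^2\le\tr G^*G\le n\log^2n$ with probability
tending to $1$. In that case $\av{\|GK_0e_k\|^2}\le t_0^{-2}\log^2n$. We conclude with
the inequality $\|G^2e_k\|\le\|G\|\,\|(G-K_0)e_k\|+\|GK_0e_k\|$.
\end{proof}

\begin{lem}[Decoupling]\label{le:dec}
Let $\varphi$ be Lipschitz with compact support. Then $\Pi(\varphi)-\Pi'(\varphi)\to0$ in
probability. If $\lambda=z+\zeta/\sqrt n$ with $\zeta$ fixed, then
\[
\Q_\lambda\Big[|1+Z|\min\big(1,|\Pi(\varphi)-\varphi(\zeta)-\Pi'(\varphi)|\big)\Big]\to0 .
\]
\end{lem}

\begin{proof}
Take $B$ so large that $\D(0,B-1)$ contains $\zeta$ and the support of $\varphi$. Put
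$\eps_n=n^{-1/2-c_2/8}$, and cover $\cW$ by $O(1/n\eps_n^2)$ discs of radius $\eps_n$. Let
$\mathcal U$ be the union of those discs whose center $z'$ satisfies
$\smin(H'-z')\le2\eps_n$.

By \eqref{eq:weg}, with probability tending to $1$ there are at most $\log^2n$ such
discs. The components of $\mathcal U$ then have diameter $o(n^{-1/2})$. By lemmas
\ref{le:G2} and \ref{le:heavy}(i), with probability tending to $1$,
\[
\|v\|\le n^{c_2/8},\qquad\|G'v\|\le n^{(1-c_2)/2}.
\]
By lemma \ref{le:Q}, the exceptional events are also negligible under $\Q_\lambda$, and
under $|1+Z|\,\Q_\lambda$ by uniform integrability. We work outside them.

Let $\lambda'$ be in the closure of $\cW\setminus\mathcal U$. Then
$\smin(H'-\lambda')\ge\eps_n$, and the resolvent identity gives
\[
f(\lambda')=f(\lambda)-(\lambda'-\lambda)(1+Z+\mathcal R),\qquad
\mathcal R=(\lambda'-\lambda)\,v^\top(H'-\lambda')^{-1}v .
\]
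It also gives $\|(H'-\lambda')^{-1}v\|\le(1+|\lambda'-\lambda|/\eps_n)\|G'v\|$. Therefore
$|\mathcal R|\le Cn^{-c_2/4}$.

Under $\Q_\lambda$ we have $f(\lambda)=0$. Because of the weight $|1+Z|$, we may assume that
$|1+Z|\ge n^{-c_2/8}$. Then the rational function
\[
\lambda'\mapsto\frac{-\det(H-\lambda')}{(1+Z)(\lambda'-\lambda)\det(H'-\lambda')}
\]
is within $1/2$ of $1$ on the closure of $\cW\setminus\mathcal U$. Its zeros are the
eigenvalues of $H$ other than $\lambda$, and its poles are those of $H'$. So none of them
lies in $\cW\setminus\mathcal U$. By the argument principle, each component of
$\mathcal U$ contained in $\cW$ has as many zeros as poles. Since $\varphi$ is Lipschitz
and $\Pi'$ is tight, the second claim follows.

Under $\Pp$, lemma \ref{le:gauss}(i) shows that $|f(\lambda)|\ge n^{-c_2/8}$ with
probability tending to $1$. The same argument then applies to
$f(\lambda')/f(\lambda)$, and gives the first claim.
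\end{proof}

\subsection{Intensity}

Write $\sigma=\sigma(|z|)$ and $\eta=\eta(y(|z|))$.

\begin{lem}[Local limit]\label{le:int}
If $\lambda=\lambda_{(n)}\to z$, then $\Sigma$ converges in law to $\sigma S$, and
\[
\mathcal I_n:=\E_1\big[p(\lambda+\Sigma)(1+\bar Z)\one_\Reg\big]\longrightarrow\rho(|z|)
\qquad\text{in }L^1 .
\]
\end{lem}

\begin{proof}
\emph{Step 1: joint limit of $(\Sigma,Z)$.} Compute $a_k,\gamma_k$ at $(\lambda,t)$. Let
$\mathcal K=\{k:\gamma_k\le1/2\}$ on $\cE$, and $\mathcal K=\varnothing$ otherwise. Set
\[
\tau_k=\frac{(G^2)_{kk}}{G_{kk}},\qquad U_k=|G_{kk}|^\beta\tau_k\one_{k\in\mathcal K},\qquad
\nu_n=\frac1n\sum_{k\in\mathcal K}|G_{kk}|^\beta\,\delta_{\tau_k}.
\]
For $k\in\mathcal K$, \eqref{eq:GK} gives $a_k/3\le|G_{kk}|\le2a_k$ and
$|\tau_k|\le C\gamma_k/t$. By \eqref{eq:mom}, $\E\int|\tau|^\theta d\nu_n\le C$. Together
with lemma \ref{le:crude} and H\"older's inequality, this shows that $U_1$ is bounded in
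$L^{p'}$ for some $p'>1$.

On $\cE$ we have $|G_{kk}|+|(G^2)_{kk}|\le Ca_k/t$ for all $k$, and
\[
\E\av{(a_k/t)^\beta\one_{\gamma_k>1/2}}\le Ct^{\theta-\beta}\to0 .
\]
Hence, by \eqref{eq:GK} and lemma \ref{le:good}, the mass of $\nu_n$ tends to
$\sigma^\beta$ in probability.

All of this also holds for the minor. By lemma \ref{le:heavy}(i), the indices outside
$\mathcal K'$ contribute $o(1)$ to the diagonal parts of $\Sigma$ and $Z$. The
off-diagonal parts tend to $0$, by lemmas \ref{le:G2} and \ref{le:heavy}(ii). So by lemma
\ref{le:heavy}(iii), every subsequence has a further subsequence along which, in law,
\[
(\nu'_n,\Sigma,Z)\longrightarrow\Big(\nu,\ \sum_kx_k,\ \sum_kx_k\tau_k\Big).
\]
Here $\nu$ is a random measure of mass $\sigma^\beta$, and given $\nu$, the process
$(x_k,\tau_k)$ is Poisson with intensity $\Lambda\otimes\nu$. Call the last two limits
$\Sigma_\infty$ and $Z_\infty$. Then $\Sigma_\infty$ has the law of $\sigma S$ and is independent
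of $\nu$. Moreover
\[
\E[Z_\infty\mid\nu,(x_k)]=\tau_*\Sigma_\infty,\qquad\text{where}\quad
\tau_*=\sigma^{-\beta}\int\tau\,d\nu .
\]

\emph{Step 2: computation of $\tau_*$.} We have
\[
Ge_2-(0,G'e_2)=(G_{12}/G_{11})\,Ge_1 .
\]
The variables $\|Ge_1\|$ and $1/G_{11}=f(\lambda)$ are tight. By exchangeability,
$G_{12}\to0$ in probability. Hence the left side tends to $0$ in probability.

Also $1/G_{22}$ is tight, and $|G_{22}|\le2a_2$ on $\cE$. So \eqref{eq:mom} implies that
$\Pp(2\in\mathcal K)\to1$, and likewise $\Pp(2\in\mathcal K')\to1$. Thus $U_2-U'_2\to0$ in
probability. By uniform integrability, $\av U-\av{U'}\to0$ in $L^1$.

For every bounded Lipschitz function $\chi$, it follows that
\[
\E[\av U\chi(\av U)]=\E[U_1\chi(\av U)]=\E[U_1\chi(\av{U'})]+o(1).
\]
Now $G_{11}=1/f(\lambda)$ and $\tau_1=(1+Z)/f(\lambda)$. We pass to the limit. As $\chi$ is
arbitrary, almost surely
\[
\sigma^\beta\tau_*=-\E\Big[\frac{1+\tau_*\Sigma_\infty}
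{|z+\Sigma_\infty|^\beta(z+\Sigma_\infty)}\Bigm|\nu\Big].
\]
We know that $\E|z+\Sigma_\infty|^{-\beta}=\sigma^\beta$. Applying $\partial_z$ to the identity
$\E|z+sS|^{-\beta}=s^{-\beta}F(|z|/s)$ at fixed $s$ gives
\[
\E\big[|z+\Sigma_\infty|^{-\beta}(z+\Sigma_\infty)^{-1}\big]=\sigma^\beta\eta/(\beta z).
\]
Therefore $2\tau_*=-(1-\tau_*z)\eta/(\beta z)$. So $\tau_*$ is deterministic, and
\[
1-\tau_*z=\frac\alpha{\alpha-\eta}.
\]

\emph{Step 3: passage to the density.} Define $\mathcal I_n^\eps$ like $\mathcal I_n$, with
$p_\eps$ in place of $p$. By steps 1 and 2, and the uniform integrability in lemma
\ref{le:Q}(i),
\[
\mathcal I^\eps_n\longrightarrow
\E\big[p_\eps(z+\sigma S)(1+\overline{\tau_*\sigma S})\big]\qquad\text{in }L^1 .
\]
The density of $\sigma S$ at $-z$ is $\eta F(y(|z|))/(2\pi|z|^2)$. So as $\eps\to0$, the right
side tends to $\rho(|z|)$. It remains to show that
\begin{equation}\label{eq:equi}
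\lim_{\eps\to0}\limsup_{n\to\infty}\E|\mathcal I_n-\mathcal I_n^\eps|=0 .
\end{equation}

Let $\cG_L$ be the event that $\smin(H'-\lambda)\ge t$, that $\tr(DG'^*G')\le L$, and that
$N=D^{1/2}G'D^{1/2}$ has at least four singular values larger than $1/L$. As in step 1,
the off-diagonal part of $N$ tends to $0$ in Hilbert--Schmidt norm, while its diagonal
converges to a Poisson process. Hence $\lim_L\liminf_n\Pp(\cG_L)=1$. By lemma
\ref{le:Q}(i)--(ii), it suffices to prove \eqref{eq:equi} with the indicator of $\cG_L$
inserted, for fixed $L$. On $\cG_L$, dropping $\one_\Reg$ costs at most $CL^2t$, by lemma
\ref{le:gauss}(i) with $\vartheta=2$.

Fix $(H',D)$ in $\cG_L$. After a unitary change of the variables $\xi$, we have
$\Sigma=\sum_js_j\xi_j^2$, where the $s_j$ are the singular values of $N$, and
$Z=\xi^\top N_2\xi$, where $N_2$ has trace norm at most $L$. In
$\E_\xi[e^{i\Re(\bar x\Sigma)}\bar Z]$, only the diagonal entries of $N_2$ contribute, by
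symmetry under sign flips. Therefore \eqref{eq:chf} gives
\[
\big|\E_\xi\big[e^{i\Re(\bar x\Sigma)}(1+\bar Z)\big]\big|\le(1+L)(1+|x|^2/L^2)^{-3/2}.
\]
This bound is integrable over $x\in\C$. So the complex measures
$\E_\xi[1+\bar Z;\,\Sigma\in\cdot\,]$ have densities which are uniformly bounded and
uniformly equicontinuous. Since $p$ and $p_\eps$ tend weakly to $\delta_0$, as $n\to\infty$
and $\eps\to0$ respectively, \eqref{eq:equi} follows.
\end{proof}

\subsection{Proof of theorem \ref{th:loc}(i)}

Let $\varphi\ge0$ be Lipschitz with compact support, and let
$\mathcal L_n(x)=\E e^{-x\Pi(\varphi)}$ for $x>0$. Then
\[
-\partial_x\mathcal L_n(x)=\E\sum_j\varphi(\zeta_j)\,e^{-x\Pi(\varphi)} .
\]
We first show that a factor $c_j$ may be inserted in this sum, where
\[
c_j=\sum_{i\text{ regular}}\frac{u_j(i)^2}{u_j^\top u_j},\qquad
\hat c_j=\sum_{i\text{ regular}}\frac{|u_j(i)|^2}{|u_j^\top u_j|}\ge|c_j| .
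\]
By \eqref{eq:uv}, \eqref{eq:KR} and lemma \ref{le:Q}(i),
\[
\E\sum_j\varphi(\zeta_j)\hat c_j\le C,\qquad
\E\sum_j\varphi(\zeta_j)\hat c_j\one_{|u_j^\top u_j|<1/L}\le C/L .
\]
On the event of lemma \ref{le:reg}, we have $|1-c_j|\le2n^{-c}\hat c_j$. On its complement,
whose probability tends to $0$, we use
\[
|1-c_j|\le1+L+\hat c_j\one_{|u_j^\top u_j|<1/L},\qquad
\Pi(\varphi)e^{-x\Pi(\varphi)}\le1/x .
\]
Letting $n\to\infty$ and then $L\to\infty$, we see that inserting $c_j$ changes the
expectation by $o(1)$.

Put $\lambda=z+\zeta/\sqrt n$. We use exchangeability and \eqref{eq:KR}, and then lemmas
\ref{le:dec} and \ref{le:int} with dominated convergence in $\zeta$:
\begin{align*}
-\partial_x\mathcal L_n(x)
&=\int\varphi(\zeta)\,\Q_\lambda\big[(1+\bar Z)e^{-x\Pi(\varphi)}\big]\,d^2\zeta+o(1)\\
&=\int\varphi(\zeta)e^{-x\varphi(\zeta)}\,\E\big[\mathcal I_n\,e^{-x\Pi'(\varphi)}\big]\,d^2\zeta+o(1)\\
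&=\mathcal L_n(x)\,\rho(|z|)\int\varphi\,e^{-x\varphi}\,d^2\zeta+o(1).
\end{align*}
The errors are bounded on compact subsets of $(0,\infty)$. By tightness,
$\mathcal L_n(x)\to1$ as $x\to0$, uniformly in $n$. Solving the differential equation gives
\[
\mathcal L_n(1)\longrightarrow\exp\Big(-\rho(|z|)\int(1-e^{-\varphi})\,d^2\zeta\Big),
\]
which is the Laplace functional of the Poisson process. \qed

\section{Convergence of the spectral measure}\label{se:law}

\subsection{Proof of theorem \ref{th:law}}

We use two known results. By \cite[Theorem 1.5]{CO}, if the pairs $(X_{jk},X_{kj})$ are
i.i.d.\ and jointly regularly varying with index $\alpha$, and the diagonal entries are
i.i.d.\ with tail $O(x^{-\alpha})$, then $\nu_{H-z}$ converges a.s.\ for each $z$. The limit
is deterministic and depends only on $z$, $\alpha$ and the angular measure of the pairs,
which is fixed by (H). By \cite[Lemma A.2]{BCC}, if in addition $\log$ is uniformly
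integrable in probability for $(\nu_{H-z})$, for almost every $z$, then $\mu_H$ converges in
probability to a law $\mu$ determined by these limits.

Let $z\ne0$. Lemma \ref{le:crude} gives $\E\omega_1\le C$ for all $0<t\le1$, and so
$\E\nu_{H-z}([0,t])\le Ct$. For $0<p<\alpha$, the $p$-th moment of $\nu_{H-z}$ is at most the
average of the $p$-th powers of the norms of the rows \cite[Lemma B.6]{BCC}. This has
bounded expectation, by lemma \ref{le:heavy}(i). Uniform integrability follows. The limit
$\mu$ is isotropic, because $e^{i\phi}H$ has the law of $H$.

For $r>0$, the average of $-\frac zn\tr(H-z)^{-1}$ over the circle $|z|=r$ equals
$\mu_H(\D(0,r))$. Take $\lambda=r$ and $Y=H_{11}-\Sigma$, which is an isotropic variable. By
rotation invariance and exchangeability,
\[
\E\mu_H(\D(0,r))=\E\frac r{r-Y}=\Pp(|Y|<r).
\]
If $r>r_\alpha$, lemma \ref{le:int} gives
\begin{equation}\label{eq:count}
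\E\mu_H(|z|>r)\longrightarrow\Pp(\sigma(r)|S|>r)=F(y(r))=\int_{|z|>r}\rho(|z|)\,d^2z .
\end{equation}
The last equality uses $d\log r=(1-\eta/\alpha)\,d\log y$. This identifies $\mu$ outside the
circle. Since $r^\alpha=y^\alpha F(y)$ and $F(y)\sim y^{-\beta}$, we have
$F(y(r))\sim r^{-\alpha}$.

It remains to show that $\mu$ charges every disc. For real $x>0$, let
\[
\Phi_n(x,t)=\frac1{2n}\,\E\log\det\big(t^2+(H-x)(H-x)^*\big).
\]
Fix $r>0$, and let $x\in[r/2,r]$. Then $0\le\partial_t\Phi_n=\E\omega_1\le C$. With
$Y_t=H_{11}-h^\top K'h$,
\[
\partial_x\Phi_n(x,t)=-\Re\,\E g_1=\E\frac{\Re(x-Y_t)}{b^2+|x-Y_t|^2}.
\]
The law of $(b,Y_t)$ is invariant under rotations of $Y_t$. The circular average of the
last integrand is nonnegative, being the radial derivative of a radial subharmonic
function. It is at least $c(r)>0$ when $b+|Y_t|\le r/4$.

Fix $t\le\min(1,r/8)$. We have $\E\,m(w'_{x,t})\le C$, with $C$ independent of $t$. By the
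proof of lemma \ref{le:step}, any limit in law of $b+|Y_t|$ is dominated by
$t+2m^{1/\beta}S_+$, where $m$ is independent of $S_+$ and $\E m\le C$. Since $S_+$ charges
every neighborhood of $0$, we get $\liminf_n\partial_x\Phi_n(x,t)\ge c$, with $c>0$
independent of $t$ and $x$. Jensen's formula now gives
\[
\log2\;\E\mu_H(\D(0,r))\ge\Phi_n(r,0)-\Phi_n(r/2,0)\ge cr/2-Ct-o(1).
\]
Taking $t$ small concludes the proof. \qed

\subsection{Proof of theorem \ref{th:loc}(iii)}

Let $\varphi\ge0$ be Lipschitz, with compact support and integral $1$. Let $\Pi_z^L$ be the
part of the process $\sum_j\delta_{\sqrt n(\lambda_j-z)}$ which comes from
$(L,\eps)$-localized eigenvalues. By parts (i) and (ii) of the theorem, for every
$|z|>r_\alpha$,
\[
\lim_{L\to\infty}\liminf_{n\to\infty}\E\,\Pi^L_z(\varphi)\ge\rho(|z|).
\]
If $\mathcal B$ is a compact subset of $\{|z|>r\}$, then for $n\gg1$,
\[
\frac1n\,\E\,\#\{j:|\lambda_j|>r,\ \lambda_j\text{ is $(L,\eps)$-localized}\}
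\ge\int_{\mathcal B}\E\,\Pi_z^L(\varphi)\,d^2z .
\]
We apply Fatou's lemma in $n$ and monotone convergence in $L$, and then let $\mathcal B$
exhaust $\{|z|>r\}$. The resulting lower bound equals the limit \eqref{eq:count} of the
total count. \qed

\appendix

\section{Gaussian quadratic forms}

\begin{lem}[Gaussian small balls]\label{le:gauss}
Let $(\xi_0,\xi)$ be a standard complex Gaussian vector. Let $d>0$, let $N$ be a symmetric
matrix, let $P,Q\ge0$, and let $0\le\vartheta\le2$. Set $Y=\sqrt d\,\xi_0-\xi^\top N\xi$ and
$\mathsf P=(\xi^*Q\xi/\tr Q)^\vartheta\,\Pp$. For an absolute constant $C$:
\begin{enumerate}[(i)]
\item under the measure $e^{-\xi^*P\xi}\,\mathsf P$, the density of $Y$ at $x\ne0$ is at most
\[
C\min\Big(\frac1{|x|(|x|+\|N\|)},\ \frac1{|x|^2(1+\|P\|)}\Big);
\]
\item for $z\in\C$ and $y>0$,
\[
\mathsf P\big(\xi^*P\xi+|Y-z|\le y\big)\le\frac{Cy\min(1,y/|z|)}{|z|+\|N\|+\|P\|}.
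\]
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\tr Q=1$. Then $(\xi^*Q\xi)^\vartheta\le Ce^{\xi^*Q\xi/2}$, so $\mathsf P$ is
at most a constant times the Gaussian law with covariance $(1-Q/2)^{-1}\ge1$. The linear
change of variables which makes this law standard does not decrease $\|N\|$ or $\|P\|$. We
may therefore assume that $\vartheta=0$.

By the Takagi factorization, $\xi^\top N\xi$ has the law of $\sum_js_j\xi_j^2$, where the
$s_j$ are the singular values of $N$. If $\mathsf g$ is a real standard Gaussian, then
\begin{equation}\label{eq:chf}
\E e^{i\Re(\bar xs_j\xi_j^2)}=(1+|x|^2s_j^2)^{-1/2}=\E e^{-|x|^2s_j^2\mathsf g^2/2}.
\end{equation}
Hence $Y$ has the law of $\sqrt W\xi_0$, where $W=d+2\sum_js_j^2\mathsf g_j^2$ and the
$\mathsf g_j$ are independent copies of $\mathsf g$. Its density is
\[
\E\frac{e^{-|x|^2/W}}{\pi W}\le C\,\E\frac1{|x|^2+\|N\|^2\mathsf g^2}
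\le\frac C{|x|(|x|+\|N\|)}.
\]
Moreover $e^{-\xi^*P\xi}\,\Pp$ is $\det(1+P)^{-1}$ times a Gaussian law, under which $Y$ has
the same form. This proves (i).

Integrating the first bound of (i) over $\D(z,y)$ gives (ii) without the term $\|P\|$. To
obtain that term when $y\le|z|/2$, apply the second bound of (i) to $P/y$. When $y>|z|/2$,
use $\Pp(\xi^*P\xi\le y)\le y/\|P\|$.
\end{proof}

\section{Sums of heavy tailed variables}

Let $d_k$ be i.i.d.\ copies of $n^{-1/\beta}A$, and let $h_k=\sqrt{d_k}\,\xi_k$, where $k$
runs over at most $n$ indices. By (H), for all $y>0$,
\begin{equation}\label{eq:tails}
c\min(n,y^{-\beta})\le n\,\Pp(d_k>y)\le Cy^{-\beta},\qquad
n\,\E[d_k;\,d_k\le y]\le Cy^{1-\beta}.
\end{equation}

\begin{lem}[Heavy tailed sums]\label{le:heavy}
The deterministic coefficients below may depend on $n$.
\begin{enumerate}[(i)]
\item If $c_k\ge0$, then $\Pp(\sum_kd_kc_k>y)\le C\av{c^\beta}y^{-\beta}$. The same holds with
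$|h_k|^2$ in place of $d_k$.
\item Let $c_{kl}\ge0$ and $\hat c_k=n^{-1}\sum_lc_{kl}$. If $\av{\hat c^\beta}\to0$, then
$\sum_{k\ne l}d_kd_lc_{kl}\to0$ in probability. In particular, if $c_{kl}=|N_{kl}|^2$, the
off-diagonal parts of $h^\top Nh$ and $h^*Nh$ tend to $0$ in probability.
\item Let $c_k,\tau_k\in\C$ with $|c_k|\le n$. Assume that
$\nu_n=n^{-1}\sum_k|c_k|^\beta\delta_{\tau_k}$ converges weakly to $\nu$ and has bounded first
moment. Then $(h_k^2c_k,\tau_k)_k$ converges to a Poisson process $(x_k,\tau_k)_k$ with
intensity $\Lambda\otimes\nu$. The sums $\sum_kh_k^2c_k\chi(\tau_k)$ and
$\sum_k|h_k^2c_k|\chi(\tau_k)$ converge jointly with it, for continuous functions $\chi$ of
at most linear growth.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), discard the event that some term exceeds $y$, and apply Markov's inequality and
\eqref{eq:tails} to the rest. The upper bounds in \eqref{eq:tails} also hold for $|h_k|^2$.

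For (ii), outside an event of probability $C(L^{-\beta}+\av{\hat c^\beta})$, we have $d_k\le L$
and $d_k\hat c_k\le1$ for all $k$. By \eqref{eq:tails}, the sum truncated in this way has
mean at most $CL^{1-\beta}\av{\hat c^\beta}$. For the last claim, compute the variance given
$(d_k)$.

For (iii), note that $h_k^2$ is isotropic and that $|c_k|/n^{1/\beta}\to0$ uniformly. By (H),
$n\,\Pp(|h_k^2c_k|>y)\sim|c_k|^\beta y^{-\beta}$, uniformly over the indices with $c_k\ne0$.
The Poisson limit theorem for independent rare events applies. The terms with
$|h_k^2c_k|\le\eps$ contribute at most $C\eps^{1-\beta}\int(1+|\tau|)\,d\nu_n$ in mean to the
sums.
\end{proof}

\end{document}
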